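\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,tikz}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\QMA}{\mathsf{QMA}}
\newcommand{\BQP}{\mathsf{BQP}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\newcommand{\proj}[1]{\ket{#1}\bra{#1}}
\newcommand{\hl}{{\triangleleft}}
\newcommand{\hr}{{\triangleright}}
\newcommand{\hs}{{\star}}

\title{The quantum complexity of gapped Khovanov homology}
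\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Schmidhuber, Reilly, Zanardi, Lloyd and Lauda gave a quantum algorithm for small Betti numbers of Khovanov homology. It is efficient when the Hodge Laplacian has an inverse-polynomial spectral gap and its Gibbs state can be prepared. Their hardness results come from the Jones polynomial and control neither hypothesis.

We determine the complexity of the problem under these hypotheses. For a knot diagram with $m$ crossings and any fixed $\varepsilon>0$, it is $\QMA$-complete to decide whether the Laplacian in a given bidegree has a nonzero kernel or is bounded below by $m^{1-\varepsilon}$. Given a spectral gap and a circuit for the Gibbs state, computing a small Betti number is $\BQP$-complete, already when it is promised to be $1$ or $2$. This answers two questions of Schmidhuber et al., and shows that their algorithm gives a superpolynomial speedup unless $\mathsf{BPP}=\BQP$. The Jones polynomials of our hard instances are classically computable in polynomial time.

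Both results follow from a construction that turns a quantum verification circuit into a Khovanov Laplacian, preserving the dimension of the kernel and controlling the gap.
\end{abstract}

\tableofcontents

\section{Introduction}

A quantum algorithm that is efficient under a promise gives a speedup only if the problem remains hard under that promise. For the Jones polynomial this is well understood: the approximation computed in \cite{AJL} is $\BQP$-complete \cite{AA}. We prove the corresponding statement for its categorification, Khovanov homology \cite{Kh}.

\paragraph{Khovanov homology on a quantum computer.}
The Betti number $\beta_{ij}$ of Khovanov homology is the dimension of the kernel of a sparse Hamiltonian, the Hodge Laplacian $\Delta_{ij}$ of a knot diagram. The algorithm of Schmidhuber, Reilly, Zanardi, Lloyd and Lauda \cite{S} prepares a Gibbs state of $\Delta_{ij}$, projects it onto the kernel, and recovers $\beta_{ij}$ from SWAP tests. Its running time is polynomial in the number of crossings, the Betti number, the inverse gap and the cost of preparing the state.

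\paragraph{Hardness under the hypotheses of the algorithm.}
The same paper proves that approximating $\beta_{ij}$ is $\mathsf{DQC}_1$-hard, $\BQP$-hard or $\#\mathsf P$-hard, depending on the accuracy. These reductions use only the Euler characteristic. They give no information about the spectrum, so the hard instances might all violate the hypotheses of the algorithm. Its authors ask whether some regime is $\BQP$-complete, and whether perturbative gadgets can establish $\QMA_1$-hardness \cite[Sections 5.3 and 10]{S}. The obstacle is that the Laplacian has no adjustable coefficients. It is determined by a planar diagram.

\subsection{Results}

\paragraph{$\QMA$-completeness.}
Theorem~\ref{thm:qma} shows that, for every real $c<1$, it is $\QMA$-complete to distinguish $\beta_{ij}>0$ from $\Delta_{ij}\ge m^{c}$, where $m$ is the number of crossings. The hard instances satisfy $\|\Delta_{ij}\|\le m$, so the promised gap is nearly as large as the norm. As a consequence, preparing the Gibbs state of a Khovanov Laplacian at temperature $1$ is $\QMA$-hard (Corollary~\ref{cor:gibbs}).

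\paragraph{$\BQP$-completeness.}
Theorem~\ref{thm:bqp} shows that the promise problem solved by the algorithm of \cite{S} is $\BQP$-complete. It remains so when $\beta_{ij}\in\{1,2\}$, the spectral gap is at least $m^{1-\varepsilon}$, and the input includes a circuit for the Gibbs state at temperature $1$. The hardness is for $\BQP$ itself, with two-sided error.

\paragraph{Khovanov Laplacians simulate quantum circuits.}
Both statements come from Theorem~\ref{thm:sim}. It converts a verification circuit into a knot diagram whose harmonic chains correspond to the witnesses accepted with certainty. The Jones polynomial of the resulting knot is classically computable in polynomial time. Thus none of the hardness is inherited from the Euler characteristic.

\paragraph{Gadgets.}
We work in the lowest quantum degree, where the Khovanov complex is the independence complex of a chord diagram, and where twist regions act as vertex weights. The main step, in Section~\ref{sec:gadgets}, realizes arbitrary configurations of rational subspaces by chord diagrams, with control of the inner product. A diagram with twenty chords exchanges two signals and so removes the restriction imposed by planarity. Section~\ref{sec:chain} turns a circuit into a spin chain, and Section~\ref{sec:gap} implements that chain with one gadget of bounded size per site.

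\subsection{Related work}

The closest earlier work is \cite{S}. Classical algorithms for closed braids on few strands are studied by Przytycki and Silvero \cite{PS} and by Kelom\"aki and Sch\"utz \cite{KS}. We know of no earlier hardness result for Khovanov homology under a spectral promise.

For clique complexes, Crichigno and Kohler \cite{CK} proved $\QMA_1$-hardness of homology. King and Kohler \cite{KK} added a gap promise by using vertex weights (see also \cite{Bar}), and Hayakawa \cite{Hay} removed the weights. Wang \cite{Wang} treats fermionic complexes on a line. Gyurik et al.\ \cite{GSKDH} showed that a persistence problem is $\BQP_1$-hard and lies in $\BQP$. The complexes in those works are not required to come from knots, and we do not use their gadgets. To pass from $\QMA_1$ to $\QMA$ we use the theorem of Grewal and Rudolph \cite{GR}.

Our starting point is the description of extreme Khovanov homology by Gonz\'alez-Meneses, Manch\'on and Silvero \cite{GMS}. Replacing a weighted vertex by copies is the idea of \cite{Hay}, although our copies are arranged differently. Our use of paths as wires is modelled on Csorba's subdivision lemma \cite{Cso}. The spin chain is a variant of the constructions in \cite{KSV,AGIK}. The treatment of two-sided error combines the dyadic probabilities of \cite{JKNN} with a counter in the spirit of \cite{JW}.

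\section{Background on extreme Khovanov homology}

\subsection{The Hodge Laplacian}

Let $D$ be a knot diagram with $m$ ordered crossings. An enhanced state consists of a resolution $r\in\{0,1\}^m$ and a label $\mathbf 1$ or $X$ on each of its loops. Its bidegree is $i=|r|$ and $j=|r|+\#\mathbf 1-\#X$. As in \cite{S}, we omit the overall degree shifts, which can be read off from $D$. The enhanced states are an orthonormal basis of the chain spaces $C^{i,j}(D)$. The Khovanov differential $d$ defines
\[
\Delta_{ij}=(d^\dagger d+dd^\dagger)|_{C^{i,j}(D)},\qquad \beta_{ij}=\dim\ker\Delta_{ij}.
\]
These matrices have integer entries, and we work over $\R$. They are sparse, have polynomial norm and have efficiently computable entries. Hence phase estimation for $\Delta_{ij}$ to inverse-polynomial precision takes polynomial time \cite[Section 4]{S}.

For a positive semidefinite operator $A$, we write $\gap(A)$ for its least nonzero eigenvalue, with $\gap(0)=\infty$. A \emph{circuit for} an isometry means a circuit that can be computed in polynomial time for any prescribed inverse-polynomial accuracy.

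\subsection{Independence complexes}

For a graph $G$, let $C(G)$ be the exterior algebra on its vertices modulo the products $uv$ of adjacent vertices. The independent sets form a basis, graded by size. The differential is left multiplication by the sum of all vertices. We write $H(G)$ for the cohomology, and call $G$ \emph{acyclic} if $H(G)=0$.

Positive vertex weights $w_v$ define an inner product in which the independent sets are orthogonal and $\|S\|^2=\prod_{v\in S}w_v$. The norm of a cohomology class is the least norm of a representative, which is attained by the harmonic one. Multiplication by the sum of a set $A$ of vertices is a compression of exterior multiplication, so its squared norm is at most $\sum_{v\in A}w_v$. We use four standard facts.

\begin{enumerate}
\item[(F1)] We have $C(G\sqcup G')=C(G)\otimes C(G')$, with Laplacian $\Delta\otimes1+1\otimes\Delta'$. In particular $H(G\sqcup G')=H(G)\otimes H(G')$ isometrically. If $v$ is an isolated vertex, the Laplacian is at least $w_v$ and the graph is acyclic.

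\item[(F2)] Setting vertices to zero gives a chain map onto the complex of an induced subgraph, called \emph{restriction}. Let $N[v]$ consist of $v$ and its neighbours. Separating the sets that contain $v$ gives an exact sequence
\[
\cdots\to H^q(G)\to H^q(G-v)\to H^q(G-N[v])\to H^{q+1}(G)\to\cdots,
\]
whose first two maps are restrictions. If $v$ is the neighbour of a leaf, it follows that $H^{q+1}(G)\cong H^q(G-N[v])$.

\item[(F3)] Let $P_n$ be the path with $n$ vertices. By the last statement, $P_{3k+1}$ is acyclic, while $H(P_{3k-1})$ and $H(P_{3k})$ are one-dimensional and lie in degree $k$; see \cite{Koz}.

\item[(F4)] A maximal independent set $S$ is a cocycle. Suppose an induced subgraph $Y$ contains an induced matching with $|S|$ edges, each containing an element of $S$. Then $S$ restricts to a nonzero class of $H(Y)$, because it restricts to a generator of $H(P_2)^{\otimes|S|}$. This is the cross-cycle argument of \cite{Jon}.
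\end{enumerate}

\subsection{From weighted chord diagrams to knots}

A \emph{chord diagram} is a finite set of semicircles with distinct endpoints on the real line. Each is \emph{upper} or \emph{lower}, and chords on the same side are disjoint. Two chords are adjacent if their endpoints alternate. We use the same letter for a chord diagram and for this graph.

Close the line to a circle, and replace every chord by a crossing whose $0$-smoothing restores the circle. This gives a link diagram $D$.

\begin{proposition}[Gonz\'alez-Meneses, Manch\'on and Silvero {\cite[Section 4]{GMS}}]\label{prop:gms}
The enhanced states of $D$ with $j=-1$ are those whose $1$-smoothed crossings form an independent set of the chord diagram $G$ and whose loops are all labelled $X$. This bijection identifies $C^{*,-1}(D)$ with $C(G)$.
\end{proposition}

The identification is an isometry when all weights are $1$. In particular $\|\Delta_{i,-1}\|\le m$. Given positive integer weights $w$, let $D(G,w)$ be the link diagram obtained after replacing each chord $v$ by $w_v$ parallel copies. Let $\sigma_v$ be the sum of these copies.

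\begin{lemma}\label{lem:twist}
If all $w_v$ are even, then $D(G,w)$ is a knot diagram with $\sum_vw_v$ crossings. The substitution $v\mapsto\sigma_v$ is an isometric chain map from the weighted complex $C(G)$ into $C^{*,-1}(D(G,w))$. The orthogonal complement of its image is a subcomplex on which the Laplacian is at least $\min_vw_v$.
\end{lemma}

\begin{proof}
The copies of a chord form a twist region. A twist region of even length connects its four ends as its $0$-smoothing does, so there is one component.

The copies of $v$ are pairwise nonadjacent and have the same neighbours. Complete $\sigma_v$ to an orthogonal basis of their span by vectors $\xi_{v,2},\dots,\xi_{v,w_v}$. The monomials in the $\sigma$'s and $\xi$'s whose support is independent in $G$ form an orthogonal basis of the complex in Proposition~\ref{prop:gms}. The differential is multiplication by $\sum_v\sigma_v$. The complex therefore splits orthogonally according to the $\xi$-part of a monomial.

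Since $\|\sigma_v\|^2=w_v$, the summand with trivial $\xi$-part is the weighted complex $C(G)$. A summand whose $\xi$-part has support $A\neq\emptyset$ is a shifted copy of the weighted complex of $G$ with the neighbours of $A$ deleted. The vertices of $A$ are isolated in that graph, so (F1) applies.
\end{proof}

\section{Gadgets for Khovanov homology}\label{sec:gadgets}

\subsection{Overview}

A \emph{gadget} is a chord diagram $G$ with marked points $t_1<\dots<t_r$ on the line, called \emph{ports}. No port may be an endpoint of a chord or lie between the endpoints of an upper chord. Let $N(t)$ be the set of lower chords that have $t$ between their endpoints. An upper chord can be drawn from $t$ to a point outside the gadget, and its neighbours in $G$ are exactly $N(t)$.

For a set $S$ of ports, let $G_S$ be $G$ with $N(t)$ deleted for all $t\in S$. Let $G^t$ be the graph $G$ with one new vertex, also called $t$, adjacent to $N(t)$. By (F2),
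\begin{equation}\label{eq:port}
H^q(G^t)\to H^q(G)\to H^q(G_t)\to H^{q+1}(G^t)
\end{equation}
is part of a long exact sequence.

\begin{definition}
Let $K_1,\dots,K_r$ be subspaces of a Euclidean space $V$. The gadget $G$ \emph{encodes} the list $(K_1,\dots,K_r)$ if there are a degree $q$ and an isomorphism $V\cong H^q(G)$ such that:
\begin{enumerate}
\item[(E1)] $H(G)$ and all $H(G_{t_a})$ vanish outside degree $q$;
\item[(E2)] the restriction $\rho_a\colon H(G)\to H(G_{t_a})$ has kernel $K_a$;
\item[(E3)] there are integers $e,e_v$ and a constant $\kappa>0$ such that, for the weights $w_v=\tau^{e_v}$, the class of each $\psi\in V$ has squared norm $\kappa\tau^e(1+O(1/\tau))\|\psi\|^2$ as $\tau\to\infty$, uniformly in $\psi$.
\end{enumerate}
The gadget is \emph{exclusive} if $G_S$ is acyclic whenever $|S|\ge2$.
\end{definition}

Condition (E3) is needed because we will take tensor products of many gadgets. A constant distortion of each inner product could change the spectral gap exponentially.

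We will build one qubit with three ports, and then show how to permute, intersect and add the encoded subspaces. These operations generate all rational subspaces.

\subsection{Gluing}

\begin{lemma}\label{lem:glue}
Let $G'$ be obtained from a disjoint union $G\sqcup Y$ by adding one vertex $c_1$, or two nonadjacent vertices $c_1,c_2$. Write $G_a$ and $Y_a$ for $G$ and $Y$ with the neighbours of $c_a$ deleted. In the second case, assume that deleting the neighbours of both vertices makes $G$ acyclic. Then restrictions give, up to signs, a long exact sequence
\begin{equation}\label{eq:glue}
H^q(G')\to\bigl(H(G)\otimes H(Y)\bigr)^q\to\bigoplus_a\bigl(H(G_a)\otimes H(Y_a)\bigr)^q\to H^{q+1}(G').
\end{equation}
Suppose in addition that $\dim H(Y)=1$ and that each $Y_a$ is acyclic. Then:
\begin{enumerate}
\item[(i)] Restriction identifies $H(G')$ with $H(G)\otimes H(Y)\cong H(G)$, and {\rm(E3)} passes from $G$ to $G'$.
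\item[(ii)] Let $t$ be a port with $N(t)\subseteq Y$. Let $\lambda\colon H(Y^t)\to H(Y)$, $\lambda_a\colon H(Y^t)\to H((Y^t)_a)$ and $\rho_a\colon H(G)\to H(G_a)$ be the restrictions. Then the kernel of $H(G')\to H(G'_t)$ is
\[
\bigl\{(1\otimes\lambda)\Psi:\ \Psi\in H(G)\otimes H(Y^t),\ (\rho_a\otimes\lambda_a)\Psi=0\text{ for all }a\bigr\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The sets containing both $c_1$ and $c_2$ span an acyclic subcomplex. The quotient is a shifted mapping cone of $C(G)\otimes C(Y)\to\bigoplus_aC(G_a)\otimes C(Y_a)$. This gives \eqref{eq:glue} and the isomorphism in (i).

For (E3), keep the weights on $G$, give $Y$ unit weights, and give each $c_a$ weight $\tau^{-b}$. Restriction to $G\sqcup Y$ is an orthogonal projection, so it does not increase the norm of a class. Its kernel $Z$ is acyclic. Hence there is a linear map $E$, independent of the weights, that sends each cocycle $x\in C(G\sqcup Y)$ to an element of $Z$ such that $x+Ex$ is a cocycle of $C(G')$. Every monomial in $Z$ contains some $c_a$. The weighted operator norm of $E$ is therefore $O(\tau^{C-b/2})$, with $C$ independent of $b$. For large $b$ we get $\|x+Ex\|^2=(1+O(1/\tau))\|x\|^2$. Together with (F1), this proves (i).

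By \eqref{eq:port}, the kernel in (ii) is the image of $H((G')^t)$. Now apply \eqref{eq:glue} with $Y^t$ in place of $Y$.
\end{proof}

\begin{lemma}\label{lem:rotate}
If $(K_1,\dots,K_r)$ can be encoded, then so can $(K_r,K_1,\dots,K_{r-1})$. Moreover, $(K_1,\dots,K_r)$ can be encoded by an exclusive gadget.
\end{lemma}

\begin{proof}
Place the given gadget $G$, of degree $q$, inside $(-1,1)$. Add
\begin{align*}
\text{upper chords}\quad&c=(t_r,3),\quad y_2=(4,7),\quad y_4=(-5,-2),\\
\text{lower chords}\quad&y_1=(2,5),\quad y_3=(-3,6),\quad y_5=(-7,-4).
\end{align*}
Then $Y=y_1y_2y_3y_4y_5$ is a path, and the neighbours of $c$ are $N(t_r)$ and $y_1$. The new gadget $G'$ has ports $t=-6$ and $t_1,\dots,t_{r-1}$. We have $N(t)=\{y_5\}$, and $y_3$ is added to each $N(t_a)$.

Since $Y-y_1=P_4$ is acyclic, Lemma~\ref{lem:glue}(i) gives $H(G')\cong V$ in degree $q+2$, with (E3). Next, $Y_t=P_4$ and $Y_t-y_1=P_3$, so \eqref{eq:glue} puts $H(G'_t)$ in degree $q+2$. We have $Y^t=P_6$, and deleting either end of $P_6$ is an isomorphism on cohomology by (F2). Thus the kernel at $t$ is $K_r$, by Lemma~\ref{lem:glue}(ii).

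Let $S$ be a nonempty set of old ports. Then $Y_S=P_2\sqcup P_2$, the restriction $H(Y)\to H(Y_S)$ is an isomorphism, and $Y_S-y_1$ is acyclic. Hence
\begin{equation}\label{eq:old}
H(G'_S)\cong H(G_S)\otimes H(Y),
\end{equation}
compatibly with restriction from $G'$. This proves the first assertion.

The graph $G'_{S\cup\{t\}}$ is acyclic, because $y_4$ is isolated in it. Perform the construction $r$ times, which restores the order of the list. A set of at least two ports becomes acyclic when its last member is renewed, and it stays acyclic by \eqref{eq:old}.
\end{proof}

\subsection{A qubit and a crossing}

For $n\in\{16,18\}$, consider the chords
\[
p_k=(4k-3,\,4k+3)\quad(0\le k\le n),\qquad z=(12,\,4n-12).
\]
The chord $p_k$ is lower for even $k$ and upper for odd $k$, and $z$ is lower. The graph is the path $p_0\cdots p_n$ together with a vertex $z$ adjacent to $p_3$ and $p_{n-3}$. For even $k$, \emph{port $k$} is the point $4k$. Its set $N$ consists of $p_k$, together with $z$ if $3<k<n-3$. Call this diagram $A$ for $n=16$ and $B$ for $n=18$; see Figure~\ref{fig:B}. Both are symmetric under $k\mapsto n-k$.

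\begin{figure}[ht]
\centering
\begin{tikzpicture}[x=0.17cm,y=0.17cm]
\draw[gray] (-5,0)--(77,0);
\foreach \n in {0,2,...,18}
 \draw[thick] ({4*\n-3},0) arc[start angle=180,end angle=360,radius=3];
\foreach \n in {1,3,...,17}
 \draw[thick] ({4*\n-3},0) arc[start angle=180,end angle=0,radius=3];
\draw[thick] (12,0) arc[start angle=180,end angle=360,x radius=24,y radius=9];
\node at (36,-7.3) {$z$};
\foreach \n in {0,8,10,12,18}
 {\fill ({4*\n},0) circle (2pt); \node at ({4*\n},4.6) {\small $\n$};}
\end{tikzpicture}
\caption{The gadget $B$. A subspace entering at port $0$ leaves at port $10$, and one entering at port $8$ leaves at port $18$. Their sum appears at port $12$.}\label{fig:B}
\end{figure}

\begin{lemma}\label{lem:qubit}
The space $V_0=H(A)$, with the norm given by unit weights, is two-dimensional. With the ports $0,8,16$, the gadget $A$ encodes three distinct lines in $V_0$.
\end{lemma}

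\begin{proof}
We have $A-z=P_{17}$ and $A-N[z]=P_3\sqcup P_9\sqcup P_3$. By (F2) and (F3), $H(A)$ is two-dimensional and lies in degree $6$. Similarly $A_0-z=P_{16}$ and $A_0-N[z]=P_2\sqcup P_9\sqcup P_3$, while $A_8=P_8\sqcup P_8$. Thus $H(A_0)$, $H(A_8)$ and, by symmetry, $H(A_{16})$ are one-dimensional in degree $6$.

The maximal independent set $\{p_0,p_3,\dots,p_{15}\}$ restricts to zero in $A_0$. By (F4) it is nonzero in $H(A_8)$ and in $H(A_{16})$, using the respective matchings
\begin{gather*}
p_0p_1,\ p_3p_4,\ p_6p_7,\ p_9p_{10},\ p_{12}p_{13},\ p_{15}p_{16};\\
p_0p_1,\ p_3z,\ p_6p_5,\ p_9p_8,\ p_{12}p_{11},\ p_{15}p_{14}.
\end{gather*}
This class and its mirror image show that the three kernels are distinct lines. Condition (E3) holds with all exponents zero.
\end{proof}

\begin{lemma}\label{lem:ops}
Suppose a list $(\dots,K,K')$ can be encoded. Then so can $(\dots,K',K)$ and $(\dots,K\cap K')$. If $K\cap K'=0$, then so can $(\dots,K\oplus K')$.
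\end{lemma}

\begin{proof}
Call ports $0,8$ of $B$ \emph{inputs} and ports $10,12,18$ \emph{outputs}. The table describes $B_S$ when $S$ has at most one input and at most one output. A dash means acyclic, and a number is the degree of a one-dimensional cohomology.
\[
\begin{array}{c|cccc}
&\text{no output}&10&12&18\\\hline
\text{no input}&7&-&6&-\\
0&-&6&6&-\\
8&-&-&6&6
\end{array}
\]
The first entry follows from $B-z=P_{19}$ and $B-N[z]=P_3\sqcup P_{11}\sqcup P_3$. In $B_0$ and $B_{0,18}$, apply the last statement of (F2) to the leaf $p_1$ and then to the leaf $z$. The remaining graph has the acyclic component $p_4\cdots p_{13}$. The entry for $B_{18}$ follows by symmetry. The other graphs are unions of paths:
\begin{gather*}
B_8\cong B_{10}=P_{10}\sqcup P_8,\qquad B_{8,18}\cong B_{0,10}=P_9\sqcup P_8,\qquad B_{8,10}=P_8\sqcup P_1\sqcup P_8,\\
B_{12}=P_{12}\sqcup P_6,\qquad B_{0,12}=P_{11}\sqcup P_6,\qquad B_{8,12}=P_8\sqcup P_3\sqcup P_6.
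\end{gather*}
The graphs $B_{12}-N[p_0]$ and $B_{12}-N[p_8]$ have components $P_{10}$ and $P_7$. Hence restriction gives isomorphisms
\begin{equation}\label{eq:twelve}
H(B_{0,12})\xleftarrow{\ \cong\ }H(B_{12})\xrightarrow{\ \cong\ }H(B_{8,12}).
\end{equation}

For each output $t$ we next determine the restrictions $\lambda,\lambda_0,\lambda_8$ from $H(B^t)$ to $H(B)$, $H((B^t)_0)$ and $H((B^t)_8)$. Their sources and targets are determined by the table and \eqref{eq:port}. Put $I=\{p_0,p_3,\dots,p_{18}\}$, a maximal independent set in both $B^{18}$ and $B^{12}$.

\emph{Output $18$.} Here $\lambda$ is an isomorphism, the target of $\lambda_0$ is zero, and the target of $\lambda_8$ is a line. The matching
\[
p_0p_1,\ p_3p_4,\ p_6p_7,\ p_9p_{10},\ p_{12}p_{13},\ p_{15}p_{16},\ p_{18}t
\]
shows that $\lambda_8(I)\ne0$. So $\lambda_8$ is an isomorphism. Equivalently, by \eqref{eq:port}, the graph $(B^{18})^8$ is acyclic.

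\emph{Output $10$.} Again $\lambda$ is an isomorphism, and now $\lambda_8=0$. The graph $(B^{10})^0$ is the mirror image of $(B^{18})^8$. It is therefore acyclic, and $\lambda_0$ is an isomorphism.

\emph{Output $12$.} Now $H(B^{12})$ is a plane, the three targets are lines, and $\lambda\neq0$. The kernel of $\lambda$ is the image of $H(B_{12})$. By \eqref{eq:twelve}, both $\lambda_0$ and $\lambda_8$ are nonzero on it. Also $\lambda_0(I)=0$, whereas $\lambda_8(I)\ne0$ by the matching
\[
p_0p_1,\ p_3p_4,\ p_6p_7,\ p_9p_{10},\ p_{12}t,\ p_{15}p_{14},\ p_{18}p_{17}.
\]
Thus the three functionals are pairwise linearly independent.

Now take an exclusive gadget $G$, of degree $q$, for the given list, and place $B$ to its right. Using nested upper chords, join the port of $K'$ to input $0$ and the port of $K$ to input $8$. Call the result $G'$. Lemma~\ref{lem:glue} gives $H(G')\cong V$ in degree $q+7$, with (E3). At each remaining port $u$ of $G$, it gives $H(G'_u)\cong H(G_u)\otimes H(B)$. So (E1) and (E2) persist at these ports.

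By Lemma~\ref{lem:glue}(ii), the kernels at outputs $10$ and $18$ are $K'$ and $K$. For output $12$, use $\lambda_0,\lambda_8$ as coordinates on $H(B^{12})$. The admissible $\Psi$ are the pairs in $K'\times K$, and $\lambda$ is a combination of the coordinates with both coefficients nonzero. The kernel is therefore $K+K'$.

The table and \eqref{eq:glue} put $H(G'_{10})$ and $H(G'_{18})$ in degree $q+7$. For output $12$, the middle map of \eqref{eq:glue} lives in degree $q+6$, and its kernel is $K\cap K'$ by \eqref{eq:twelve}. So (E1) holds there if $K\cap K'=0$. Keeping outputs $10$ and $18$ gives the exchange, and keeping only output $12$ gives the direct sum.

For the intersection, join both ports of $G$ to points next to input $0$, and keep only output $10$. The same calculation verifies (E1) and (E3), and gives the kernel $K\cap K'$.
\end{proof}

\subsection{Encoding arbitrary subspaces}

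The complex $C(A)$ is defined over $\Q$. Thus $V_0$ has a rational structure, for which its inner product and the three lines of Lemma~\ref{lem:qubit} are rational.

\begin{proposition}\label{prop:encode}
Let $\nu\ge2$. Every finite list of rational subspaces of $V=V_0^{\otimes\nu}$ is encoded by an exclusive gadget.
\end{proposition}

\begin{proof}
Choose a rational basis $e_0,e_1$ of $V_0$ such that the three lines are spanned by $e_0$, $e_1$ and $e_0+e_1$. Put $\nu$ copies of $A$ side by side. They encode the $3\nu$ subspaces obtained by restricting one tensor factor to one of these lines.

An entry of an encoded list can be deleted by forgetting its port, and repeated by marking a second point next to it. Lemmas~\ref{lem:rotate} and~\ref{lem:ops} provide all permutations, intersections and direct sums. It suffices to show that the family $\mathcal L$ generated by the $3\nu$ subspaces under the last two operations contains every rational subspace. This is the classical construction of M\"obius and von Staudt, which we recall.

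Intersections give the line of each product basis vector $e_x$, $x\in\{0,1\}^\nu$, and the line of $\sum_xe_x$. Let $F$ be the set of $a\in\Q$ such that $\langle e_x+ae_y\rangle\in\mathcal L$ for all $x\ne y$. It contains $0$ and is closed under inverses of nonzero elements. It contains $1$, since $\langle e_x+e_y\rangle$ is the intersection of $\langle e_x,e_y\rangle$ with $\langle\sum_u e_u\rangle\oplus\langle e_u:u\ne x,y\rangle$. For distinct $x,y,u$ and $a,b\in F$,
\begin{align*}
\langle e_x-ab\,e_u\rangle&=\langle e_x+ae_y,\ e_y+be_u\rangle\cap\langle e_x,e_u\rangle,\\
\langle e_x+ae_y+be_u\rangle&=\langle e_x+ae_y,\ e_u\rangle\cap\langle e_x+be_u,\ e_y\rangle,\\
\langle e_x+(a+b)e_y\rangle&=\langle e_x+ae_y+be_u,\ e_u-e_y\rangle\cap\langle e_x,e_y\rangle.
\end{align*}
The first identity gives $-1\in F$ and closure under products. The other two give closure under sums. Hence $F=\Q$. If $v$ is a rational vector with $v_x=1$, then
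\[
\langle v\rangle=\bigcap_{y\ne x}\bigl(\langle e_x+v_ye_y\rangle\oplus\langle e_u:u\ne x,y\rangle\bigr).
\]
So $\mathcal L$ contains all rational lines, and therefore all rational subspaces. Lemma~\ref{lem:rotate} makes the final gadget exclusive.
\end{proof}

\section{From quantum circuits to spin chains}\label{sec:chain}

A \emph{test} is a circuit $U$ over the gates $X$, $Z$, CNOT, Toffoli, $\mathrm H\otimes\mathrm H$ and controlled-$(\mathrm H\otimes\mathrm H)$, where $\mathrm H$ is the Hadamard gate. These are rational orthogonal matrices on at most three qubits. Some qubits are inputs, the others are ancillas initialized to $\ket0$, and the test rejects if a designated output qubit is $1$. Its \emph{rejection operator} on the input space is
\[
R=\bra{0}_{\rm anc}\,U^\dagger\,\proj1_{\rm out}\,U\,\ket{0}_{\rm anc}.
\]
We write $|U|$ for the number of qubits plus the number of gates.

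\begin{lemma}\label{lem:sum}
Let $P,Q\ge0$. Suppose $\gap(P)\ge\alpha$ and $\|Q\|\le b$, and suppose the compression of $Q$ to $\ker P$ has gap at least $\gamma$. Then
\[
\gap(P+Q)^{-1}\le\alpha^{-1}+2(1+b/\alpha)\gamma^{-1}.
\]
\end{lemma}

\begin{proof}
Let $E=\langle x,(P+Q)x\rangle$, and let $y$ be the projection of $x$ onto $\ker P$. Then $\|x-y\|^2\le E/\alpha$, so $\langle y,Qy\rangle\le2E+2bE/\alpha$. The squared distance from $y$ to $\ker P\cap\ker Q$ is at most $\langle y,Qy\rangle/\gamma$. Add the two squared distances.
\end{proof}

\begin{proposition}\label{prop:chain}
There are a fixed space $V=V_0^{\otimes\nu}$ and a fixed finite set $\mathcal K$ of subspaces of $V\otimes V$, each the common kernel of finitely many rational product covectors $f\otimes g$, with the following property. From a test $U$ one can compute, in polynomial time, subspaces $K_1,\dots,K_{L-1}\in\mathcal K$ and a circuit for an isometry $J_0$ from the input space to $V^{\otimes L}$ such that
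\begin{equation}\label{eq:H}
\mathsf H=\sum_{k=1}^{L-1}(1-\Pi_{K_k})_{k,k+1}
\end{equation}
satisfies $\ker\mathsf H=J_0(\ker R)$ and $\gap(\mathsf H)\ge\min(1,\gap R)/\poly(|U|)$. Here $\Pi_K$ is the orthogonal projection onto $K$.
\end{proposition}

\begin{proof}
\emph{Step 1: a program.} Let $U$ have $n$ qubits, which we call the memory. Add a processor consisting of three more ancillas. In one \emph{round}, swap the first processor qubit with memory qubits $1,\dots,n$ in turn. Then apply to the processor a permutation of its qubits, followed by at most one gate. At the end of a round we may \emph{check} that the first processor qubit is $0$.

The swaps rotate $n+1$ qubits cyclically, and the other two processor positions can hold qubits back. Thus any three qubits can be brought to the processor in $O(n)$ rounds. We choose a program with $\ell=\poly(|U|)$ rounds that checks each ancilla once, executes $U$, and checks the output. Pulled back to the initial state, the projections onto failed checks sum to
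\[
Q=\sum_{a\text{ ancilla}}\proj1_a+U^\dagger\proj1_{\rm out}U.
\]
Its kernel is $\ker R\otimes\ket0_{\rm anc}$. Lemma~\ref{lem:sum} gives $\gap(Q)\ge\min(1,\gap R)/5$.

\emph{Step 2: a clock.} Take $L=n+\ell$ sites. Each carries a memory qubit and one of the letters $\mathsf L,\mathsf M,\mathsf F,\mathsf R,\hl,\hr,\hs$. The last three letters are \emph{heads}, and they also carry the processor. The site space $E$ has dimension $2(4+3\cdot8)=56$. Allow only the adjacent pairs
\[
\mathsf{LL},\ \mathsf L\hl,\ \mathsf L\hr,\ \mathsf L\hs,\ \hl\mathsf M,\ \hr\mathsf M,\ \hl\mathsf F,\ \hr\mathsf F,\ \mathsf{MM},\ \mathsf{MF},\ \mathsf{FR},\ \hs\mathsf R,\ \mathsf{RR}.
\]
Require the first letter to be $\mathsf L$, $\hl$ or $\hr$, and the last to be $\mathsf F$, $\hs$ or $\mathsf R$. Forbid $\mathsf F,\hs,\mathsf R$ at sites $1,\dots,n$, and require the memory qubits at all other sites to be $0$. Let $H_{\rm pen}$ be the sum of the diagonal projections onto violations. Its kernel is spanned by the states with words
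\[
\mathsf L^a\hl\mathsf M^b\mathsf F\mathsf R^c,\qquad\mathsf L^a\hr\mathsf M^b\mathsf F\mathsf R^c,\qquad\mathsf L^a\hs\mathsf R^c,
\]
where $\mathsf F$ or $\hs$ is at a site greater than $n$. Call these words \emph{legal}. Each carries $n+3$ qubits. The transition rules are
\[
\mathsf L\hl\to\hl\mathsf M,\qquad\hl\to\hr\ \text{(at site 1)},\qquad\hr\mathsf M\to\mathsf L\hr,\qquad\hr\mathsf F\to\mathsf L\hs,\qquad\hs\mathsf R\to\hl\mathsf F.
\]
The last rule is used only on bonds $(k,k+1)$ with $k>n$. Applied in either direction, the rules preserve legality. They arrange all legal words in one path. Indeed, while $\mathsf F$ is at site $n+r$, the head travels from site $n+r-1$ to site $1$ and back. It then becomes $\hs$ and, unless $r=\ell$, moves $\mathsf F$ one site to the right.

When the head leaves a site $k\le n$ to the right, let the transition swap the first processor qubit with memory qubit $k$. When $\hs$ is created at site $n+r$, let it then apply the processor operation of round $r$. Following the path executes the program.

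A rule $u\to u'$ with orthogonal map $g$ contributes the term $F^\dagger F$ to $H_{\rm prop}$, where $F=\bra{u'}-g\bra u$. If round $r$ has a check, let $H_{\rm check}$ contain the projection onto a letter $\hs$ at site $n+r$ whose first processor qubit is $1$.

Let $\theta\le2L^2$ be the number of legal words. On $\ker H_{\rm pen}$, the operator $H_{\rm prop}$ is conjugate to the Laplacian of a path with $\theta$ vertices, tensored with the identity. Its gap is at least $\theta^{-2}$. Its kernel consists of the history states, that is, the uniform superpositions of all stages of the evolution of an initial state. The compression of $H_{\rm check}$ to the history states is $Q/\theta$. Two applications of Lemma~\ref{lem:sum} show that $H_{\rm pen}+H_{\rm prop}+H_{\rm check}$ has the required gap. Its kernel consists of the histories of $\ker R\otimes\ket0_{\rm anc}$.

The history isometry has a polynomial-size circuit: prepare a uniform superposition of times, perform that many transitions, and erase the time by reading the word. After assigning each one-site term to an adjacent bond, the Hamiltonian is $\sum_kh_k$. The $h_k$ come from a fixed finite set of rational positive semidefinite matrices on $E\otimes E$.

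\emph{Step 3: product constraints.} We use the argument by which ampliations of operator spaces are shown to be reflexive. Replace each site by $W=E_{\rm left}\otimes E\otimes E_{\rm right}$, a product of three copies of $E$. Across each bond, add the projection that forces the two adjacent auxiliary factors into the line of $\Phi=\sum_xe_x\otimes e_x$. Similarly force the two outermost auxiliary factors into a basis state. The kernel is tensored with a fixed state, and the lower bound on the gap persists.

Each bond kernel is now cut out by rational product covectors. The conditions on the outermost factors involve one site only. The line of $\Phi$ is cut out by $e_x^*\otimes e_y^*$ and $(e_x^*+e_y^*)\otimes(e_x^*-e_y^*)$ for $x\ne y$. Finally, write a rational covector that annihilates $\ker h_k$ as $\varphi=\sum_xe_x^*\otimes r_x$. On $(E\otimes E_{\rm right})\otimes(E_{\rm left}\otimes E)$, the product covector
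\[
\Bigl(\sum_xe_x^*\otimes e_x^*\Bigr)\otimes\Bigl(\sum_ye_y^*\otimes r_y\Bigr)
\]
takes the value $\varphi(\psi)$ on the vector that has $\psi$ in the two factors $E$ and $\Phi$ in the auxiliary factors. In each case, tensor with all basis covectors of the factors not mentioned.

Replace each bond term by the projection with the same kernel. Only finitely many terms occur, so this changes the gap by at most a constant factor.

\emph{Step 4: the site space.} Choose an orthogonal rational basis $u_0,u_1$ of $V_0$, and put $\nu=\dim W$. The $\nu$ product vectors in $V=V_0^{\otimes\nu}$ with exactly one factor $u_1$ are orthogonal and have equal length. They give a rational embedding $W\subset V$ that is a scalar multiple of an isometry. Regard the bond kernels as subspaces of $V\otimes V$. They are still cut out by rational product covectors: extend the old ones, and add $f\otimes g$ and $g\otimes f$ for $f$ vanishing on $W$. The operator \eqref{eq:H} is unchanged on $W^{\otimes L}$ and is at least $1$ on its orthogonal complement.
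\end{proof}

\section{Spectral gaps from homological perturbation theory}\label{sec:gap}

\subsection{A chord diagram for a spin chain}

For each $K\in\mathcal K$, fix nonzero rational covectors with $K=\bigcap_a\ker(f_a\otimes g_a)$. Given $K_1,\dots,K_{L-1}$, let $G_k$ be an exclusive gadget from Proposition~\ref{prop:encode} for the following list. First come the hyperplanes $\ker g_a$ for $K_{k-1}$, in decreasing order of $a$. Then come the hyperplanes $\ker f_a$ for $K_k$, in increasing order. One part is absent when $k=1$ or $k=L$. Only finitely many lists occur, and we fix their gadgets once and for all.

Place $G_1,\dots,G_L$ from left to right. For each $k$ and $a$, join the port of $\ker f_a$ in $G_k$ to the port of $\ker g_a$ in $G_{k+1}$ by an upper \emph{bond chord}. The chords of each bond are nested, so the result $\Gamma$ is a chord diagram. Let $q$ be the sum of the degrees of the $G_k$. Give the gadgets their weights $\tau^{e_v}$ from (E3), and give the bond chords weight $\omega$.

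\begin{proposition}\label{prop:gap}
There are absolute integer constants $C_0,C_1,C_2$ such that the following holds for $0<\eta\le1/2$, $\tau=\lceil C_0L/\eta\rceil$ and $\omega=\tau^{-C_1}$. The Laplacian $\Delta$ of the weighted complex $C(\Gamma)$ in degree $q$ satisfies
\[
\dim\ker\Delta=\dim\ker\mathsf H,\qquad\gap(\Delta)\ge\tau^{-C_2}\min(1,\gap\mathsf H).
\]
There are efficiently computable isometries $u_k\colon V\to C(G_k)$ such that $u_1\otimes\dots\otimes u_L$ sends each unit vector of $\ker\mathsf H$ to within $4\eta$ of $\ker\Delta$.
\end{proposition}

\begin{proof}
Throughout, $C$ denotes a constant that depends only on the fixed gadgets and may change from line to line.

\emph{The unperturbed complex.} Write $d=d_0+\delta$, where $d_0$ multiplies by the sum of the gadget chords and $\delta$ by the sum of the bond chords. The complex $(C(\Gamma),d_0)$ splits orthogonally according to the set $S$ of bond chords in a monomial. Up to a shift and a rescaling of the norm, the summand for $S$ is $\bigotimes_kC((G_k)_{S_k})$. Here $S_k$ is the set of ports of $G_k$ used by $S$.

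The tensor factors come from a finite list. On each, the weighted and unweighted norms differ by a factor of at most $\tau^C$. Hence their Laplacians have gap at least $\tau^{-C}$, and by (F1) so does the Laplacian $\Delta_0$ of $d_0$. Put $\mathcal H=\ker\Delta_0$. By (E1) and exclusivity,
\begin{equation}\label{eq:pure}
\text{every monomial occurring in $\mathcal H$ contains exactly $q$ gadget chords.}
\end{equation}
In particular, $\mathcal H$ vanishes below degree $q$, and $\mathcal H^q=\bigotimes_kH(G_k)\cong V^{\otimes L}$.

Let $\iota$ be the inclusion of $\mathcal H$, let $p$ be the orthogonal projection onto it, and let $h$ be the pseudoinverse of $d_0$. Then
\[
1-\iota p=d_0h+hd_0,\qquad h^2=0,\quad h\iota=0,\quad ph=0.
\]
We have $\|h\|\le\tau^C$ and $\|\delta\|^2\le CL\omega$. Choose $C_1$ so that $\|h\|\,\|\delta\|\le\eta$.

\emph{The perturbation lemma.} Define
\[
\iota'=(1+h\delta)^{-1}\iota,\qquad p'=p(1+\delta h)^{-1},\qquad h'=(1+h\delta)^{-1}h,\qquad d'=p\delta\iota'.
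\]
The homological perturbation lemma (see \cite{Cra}) states that $d'$ is a differential on $\mathcal H$, that $\iota'$ and $p'$ are chain maps between $(\mathcal H,d')$ and $(C(\Gamma),d)$, and that
\begin{equation}\label{eq:hpl}
p'\iota'=1,\qquad1-\iota'p'=dh'+h'd.
\end{equation}
Geometric series give $\|\iota'\|,\|p'\|\le2$, $\|h'\|\le2\|h\|$ and $\|\iota'-\iota\|\le2\eta$. The map $h$ lowers the number of gadget chords, while $\delta$ preserves it. By \eqref{eq:pure}, all higher terms in $d'$ vanish, so $d'=p\delta\iota$ exactly.

\emph{The kernel.} On $\mathcal H^q\cong V^{\otimes L}$, the map $d'$ has one component for each bond chord. Up to sign, it is the tensor product of the restrictions at the two ends of the chord, acting on sites $k$ and $k+1$. By (E2), its kernel on these two sites is
\[
\ker f_a\otimes V+V\otimes\ker g_a=\ker(f_a\otimes g_a).
\]
Thus $\ker d'|_{\mathcal H^q}=\ker\mathsf H$. Since $\mathcal H^{q-1}=0$, equation \eqref{eq:hpl} gives $H^q(\Gamma)\cong\ker\mathsf H$.

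\emph{The inner product.} Let $\iota_k\colon V\to C(G_k)$ select harmonic representatives. By (E3), there is a scalar $z_k$ with $\tau^{-C}\le z_k\le\tau^C$ such that all singular values of $\iota_k/z_k$ are $1+O(1/\tau)$. Let $u_k$ be the isometry in its polar decomposition, a matrix of bounded size. Put $Z=\prod_kz_k$. For $C_0$ large,
\begin{equation}\label{eq:iso}
\Bigl\|Z^{-1}\bigotimes_k\iota_k-\bigotimes_ku_k\Bigr\|\le(1+C/\tau)^L-1\le\eta,
\end{equation}
and the analogous estimate holds for any subset of the sites.

\emph{The gap.} Fix a bond $k$. With unit weights on the targets, the squared norms of its restriction maps sum to a fixed quadratic form on $V\otimes V$ with kernel $K_k$. This form is at least a constant times $1-\Pi_{K_k}$. Restoring the weights costs at most $\tau^C$ on these two sites. On the remaining sites we use \eqref{eq:iso}. Summing over bonds gives
\[
\|d'\psi\|^2\ge\omega\tau^{-C}Z^2\langle\psi,\mathsf H\psi\rangle\ge\omega\tau^{-C}Z^2\gap(\mathsf H)\dist(\psi,\ker\mathsf H)^2,
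\]
where the inner product and distance are those of $V^{\otimes L}$. By \eqref{eq:iso}, the least nonzero singular value $\sigma$ of $d'|_{\mathcal H^q}$ satisfies $\sigma^2\ge\omega\tau^{-C}\gap(\mathsf H)$.

Let $x\in C(\Gamma)$ be a coboundary of degree $q+1$. Then $p'x=d'y$ for some $y$ with $\|y\|\le2\|x\|/\sigma$. By \eqref{eq:hpl},
\[
x=d(\iota'y+h'x),\qquad\|\iota'y+h'x\|\le(4/\sigma+2\|h\|)\,\|x\|.
\]
If $x$ is a coboundary of degree $q$, then $p'x=0$ and $x=dh'x$. So all nonzero singular values of the differentials into and out of degree $q$ are at least $(4/\sigma+2\|h\|)^{-1}$. Their squares are the nonzero eigenvalues of $\Delta$. This proves the bound on the gap.

\emph{Harmonic representatives.} Let $y\in\mathcal H^q$ satisfy $d'y=0$. The vector $\iota y$ is orthogonal to the image of $d_0$. It contains no bond chords, so it is also orthogonal to the image of $\delta$. Hence it is orthogonal to all coboundaries, and its distance to $\ker\Delta$ equals its distance to the cocycles. Since $\iota'y$ is a cocycle, this distance is at most $2\eta\|y\|$. By \eqref{eq:iso}, the total error in the last assertion is at most $\eta+2\eta(1+\eta)\le4\eta$.
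\end{proof}

\subsection{The simulation theorem}

\begin{theorem}\label{thm:sim}
Fix $0<\varepsilon<1$. Given a test $U$ with rejection operator $R$ and a positive integer $s$, one can compute in time $\poly(|U|,s)$ a knot diagram $D$ with $m$ crossings, a bidegree $(i,j)$, and a circuit for an isometry $J$ from the input space of $U$ to $C^{i,j}(D)$, such that:
\begin{enumerate}
\item[(a)] $\beta_{ij}=\dim\ker R$;
\item[(b)] if $\gap(R)\ge1/s$, then $\gap(\Delta_{ij})\ge m^{1-\varepsilon}$;
\item[(c)] $J$ sends each unit vector of $\ker R$ to within $1/s$ of $\ker\Delta_{ij}$;
\item[(d)] $\|\Delta_{ij}\|\le m$, $\ m^{1-\varepsilon}\ge s$, and $\dim C^{i,j}(D)\le\exp(m^{1-\varepsilon}/4)$;
\item[(e)] the Jones polynomial of $D$ can be computed classically in polynomial time.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Propositions~\ref{prop:chain} and~\ref{prop:gap} with $\eta=1/(4s)$. They give an explicit $\gamma=1/\poly(|U|,s)\le1$ that bounds the gap of the weighted Laplacian from below whenever $\gap(R)\ge1/s$.

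Multiplying all weights by a common factor multiplies the matrix of the Laplacian, in the normalized monomial basis, by that factor. The weights are powers of $\tau$ with bounded exponents. Scale them up to even integers with sum $m_0=\poly(|U|,s)$, and then multiply them by a further positive integer $\Lambda$. Call the resulting weights $w$. Put $D=D(\Gamma,w)$ and $(i,j)=(q,-1)$, so that $m=\Lambda m_0$.

Lemma~\ref{lem:twist} gives (a), and gives $\gap(\Delta_{ij})\ge\Lambda\gamma$ under the hypothesis of (b). Since $q\le m_0$, the chain space has dimension at most $m^{m_0}$. A sufficiently large polynomial $\Lambda$ satisfies
\[
\Lambda\gamma\ge(\Lambda m_0)^{1-\varepsilon}\ge\max\{s,\ 4m_0\ln(\Lambda m_0)\}.
\]
This proves (b) and (d).

Let $J$ be the composition of $J_0$, the map $\bigotimes_ku_k$, and the embedding of Lemma~\ref{lem:twist}. Then (c) holds. Order the crossings gadget by gadget, with the copies of each chord consecutive. The middle map is then a tensor product of isometries of bounded size. The last map replaces the qubit of $v$ by $w_v$ qubits. It sends $\ket0$ to $\ket{0\cdots0}$ and $\ket1$ to the uniform superposition of strings of weight one. Finally, every loop of the resolution is labelled $X$. All these steps have polynomial-size circuits.

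For (e), cut $D$ between consecutive gadgets, sliding the twist regions of the bond chords to the left of each cut. This expresses $D$ as a composition of $L$ tangles. Each has boundedly many endpoints and twist regions. The Kauffman bracket of a twist region is a combination of its two crossingless tangles, with coefficients given by a linear recursion. The bracket of $D$ is therefore a product of $L$ matrices of bounded size, whose entries are efficiently computable Laurent polynomials of degree $O(m)$.
\end{proof}

\section{The computational complexity of gapped Khovanov homology}

Complexity classes are classes of promise problems, and the reductions in the two theorems below are classical polynomial-time many-one reductions.

\subsection{Completeness for \texorpdfstring{$\QMA$}{QMA}}

We use the following theorem of Grewal and Rudolph \cite{GR}. Every problem in $\QMA$ has a uniform family of verifiers, built from Hadamard, Toffoli and $X$ gates, with perfect completeness. That is, on a yes-instance some witness is accepted with probability exactly $1$. On a no-instance every witness is rejected with at least inverse-polynomial probability.

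\begin{theorem}\label{thm:qma}
Fix a real number $c<1$. Given a knot diagram with $m$ crossings and a bidegree $(i,j)$, it is $\QMA$-complete to decide whether $\beta_{ij}>0$ or $\Delta_{ij}\ge m^c$, promised that one of the two holds.
\end{theorem}

\begin{proof}
Membership was observed in \cite[Section 5.3]{S}. The verifier checks that the witness is supported on enhanced states of bidegree $(i,j)$ and applies phase estimation.

For hardness, take a verifier with perfect completeness. Replace each Hadamard gate by $\mathrm H\otimes\mathrm H$, with the second factor acting on one spare ancilla. This gives a test with $\ker R\ne0$ on yes-instances and $R\ge1/s$ on no-instances, for a polynomial $s$. Apply Theorem~\ref{thm:sim} with $1-\varepsilon\ge c$, and use (a) and (b).
\end{proof}

Write $\rho_T=e^{-\Delta_{ij}/T}/\operatorname{Tr}e^{-\Delta_{ij}/T}$ for the Gibbs state. A large gap alone makes neither counting nor thermalization easy.

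\begin{corollary}\label{cor:gibbs}
Fix $0<\varepsilon<1$. Computing $\beta_{ij}$ is $\#\mathsf P$-hard on instances with $\gap(\Delta_{ij})\ge m^{1-\varepsilon}$. If a polynomial-time quantum algorithm prepares $\rho_1$ to within $1/10$ in trace norm on these instances, then $\mathsf{NP}\subseteq\BQP$. If one does so on all instances, then $\QMA=\BQP$.
\end{corollary}

\begin{proof}
The reversible evaluation of a Boolean formula is a test whose rejection operator projects onto the unsatisfying assignments. Theorem~\ref{thm:sim} gives the first assertion.

For the others, use these instances or those of Theorem~\ref{thm:qma}, with $s\ge100$. Put $g=m^{1-\varepsilon}$. On a no-instance all energies are at least $g$. On a yes-instance the partition function is at least $1$. By (d), the weight of $\rho_1$ on energies above $g/2$ is then at most $e^{g/4}e^{-g/2}\le e^{-25}$. Phase estimation distinguishes the two cases.
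\end{proof}

\subsection{Completeness for \texorpdfstring{$\BQP$}{BQP}}

The following problem makes precise the conditions under which the algorithm of \cite{S} is efficient. As in \cite[Section 3]{S}, efficient thermalization means that an efficient preparation circuit is available.

\begin{definition}[Thermalized Khovanov homology]
The input is a knot diagram, a bidegree $(i,j)$, positive integers $b$ and $k$ in unary, and a quantum circuit preparing a state $\rho$. It is promised that:
\begin{enumerate}
\item $1\le\beta_{ij}\le b$ and $\gap(\Delta_{ij})\ge1/b$;
\item for some $T>0$, the state $\rho_T$ has weight at least $1/b$ on $\ker\Delta_{ij}$, and $\|\rho-\rho_T\|_1\le1/(100b^3)$.
\end{enumerate}
The task is to decide whether $\beta_{ij}\ge k$.
\end{definition}

A Betti number counts exact zero modes, whereas a $\BQP$ computation may err on both sides. The next lemma converts an approximate answer into an exact kernel.

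\begin{lemma}\label{lem:exact}
From an instance of a problem in $\BQP$, one can compute in polynomial time a test with $\gap(R)\ge2^{-10}$ and two distinct basis states $x_0,x_1$ of its input space such that:
\begin{itemize}
\item on a no-instance, $\ker R=\R x_1$;
\item on a yes-instance, $\dim\ker R=2$, $x_1\in\ker R$ and $\dist(x_0,\ker R)\le2^{-17}$.
\end{itemize}
\end{lemma}

\begin{proof}
Hadamard and Toffoli gates, with basis-state ancillas, suffice for $\BQP$ \cite{Aha}. After amplification we obtain a circuit over $X$, Toffoli and $\mathrm H\otimes\mathrm H$ whose rejection probability $a$ is less than $2^{-20}$ on yes-instances and greater than $15/16$ on no-instances. Its gates have entries in $\frac12\mathbb Z$. Hence $2^Na$ is an integer for a known even $N>20$ of polynomial size.

On a counter with basis $\ket y$, $0\le y<2^{N-20}$, define
\[
\Theta\ket y=\frac y{2^N}\ket y,\qquad S\ket y=\ket{y-1}\ \ (y>0),\qquad S\ket0=0,\qquad M=a-\Theta-\tfrac14S.
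\]
On a no-instance, every singular value of $M$ exceeds $15/16-2^{-20}-1/4>1/8$.

On a yes-instance, $M$ is triangular and has a zero diagonal entry at $y=2^Na$. So it is singular. Moreover $\|a-\Theta\|\le2^{-20}$, and all but one of the singular values of $S/4$ equal $1/4$. Thus $\ker M$ is a line, and the other singular values exceed $1/8$. A kernel vector satisfies $v_{y+1}=4(a-y/2^N)v_y$, so $|v_y|\le2^{-18y}|v_0|$. It follows that $\dist(\ket0,\ker M)\le2^{-17}$.

Add one qubit, and put
\[
M'=\proj0\otimes M+\proj1\otimes(1-\proj0),\qquad x_0=\ket0\ket0,\quad x_1=\ket1\ket0.
\]
It remains to build a test with $R=M'^\dagger M'/16$.

Say that a circuit \emph{block-encodes} its compression to the all-zero state of its ancillas. Products of block-encoded operators are block-encoded by using separate ancillas. A projection onto an efficiently recognizable set of basis states is block-encoded by flipping an ancilla outside the set. We also need the following four operators.
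\begin{itemize}
\item For the scalar $a$, run the given circuit on ancillas, flip a further ancilla on acceptance, and undo the circuit.
\item For $\Theta$, apply $\mathrm H^{\otimes N}$ to an ancilla register, flip a further ancilla if its value is at least $y$, and apply $\mathrm H^{\otimes N}$ again.
\item For $S$, flip an ancilla if $y=0$, and decrement $y$ cyclically.
\item For the scalar $1/4$, apply $\mathrm H^{\otimes4}$ to four ancillas.
\end{itemize}
Thus $M'$ is a signed sum of four block-encoded operators. Apply $\mathrm H\otimes\mathrm H$ to two selection ancillas, apply the selected circuit with its sign, and apply $\mathrm H\otimes\mathrm H$ again. This block-encodes $M'/4$. The controls and signs can be implemented exactly in our gate set with clean ancillas. Finally, let the test reject when all these ancillas are $0$.
\end{proof}

\begin{theorem}\label{thm:bqp}
Thermalized Khovanov homology is $\BQP$-complete. For every fixed $0<\varepsilon<1$, it remains $\BQP$-hard when $\beta_{ij}\in\{1,2\}$, $\gap(\Delta_{ij})\ge m^{1-\varepsilon}$ and $T=1$.
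\end{theorem}

\begin{proof}
Membership follows from the algorithm of \cite{S}. Let $\Pi$ be the projection onto $\ker\Delta_{ij}$, and write $\beta=\beta_{ij}$. Phase estimation implements the measurement of $\Pi$ with negligible error. On $\rho$ it succeeds with probability at least $1/(2b)$. Since $\Pi\rho_T\Pi$ is a multiple of $\Pi$, the resulting state is within $1/(50b^2)$ of $\Pi/\beta$ in trace norm. Its purity is within $1/(25b^2)$ of $1/\beta$. The possible values of $1/\beta$ are more than $1/b^2$ apart, so polynomially many SWAP tests determine $\beta$.

For hardness, apply Theorem~\ref{thm:sim} with $s=2^{17}$ to the test of Lemma~\ref{lem:exact}, and put $b=k=2$. Then $\beta=2$ on yes-instances and $\beta=1$ on no-instances. In both cases $\gap(\Delta_{ij})\ge m^{1-\varepsilon}$. By (d),
\[
\|\rho_1-\Pi/\beta\|_1\le2\exp\bigl(-\tfrac34m^{1-\varepsilon}\bigr)\le2^{-15}.
\]

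Let $P$ be the projection onto the span of $Jx_1$ on a no-instance, and onto the span of $Jx_0,Jx_1$ on a yes-instance. These $\beta$ vectors are orthonormal. By (c), each lies within $2^{-16}$ of $\ker\Delta_{ij}$. Hence the Hilbert--Schmidt norm satisfies
\[
\|P-\Pi\|_2^2=2\beta-2\operatorname{Tr}(P\Pi)\le2\beta\cdot2^{-32}.
\]
Since $P-\Pi$ has rank at most $2\beta$, we get $\|P/\beta-\Pi/\beta\|_1\le2^{-15}$.

The preparation circuit first runs the original $\BQP$ algorithm with exponentially small error. If it rejects, the circuit prepares $Jx_1$. If it accepts, the circuit prepares $Jx_0$ or $Jx_1$ with equal probability. The reduction can write down this circuit without knowing the answer, and with accuracy such that its output is within $2^{-15}$ of $P/\beta$. The total error is at most $3\cdot2^{-15}<1/800$, as the promise requires.
\end{proof}

The Betti number depends only on the knot and the bidegree, and the reduction that produces them is classical. So a classical polynomial-time algorithm for the instances on which the algorithm of \cite{S} is efficient would imply $\mathsf{BPP}=\BQP$.

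\section{Conclusion}

Khovanov Laplacians of knot diagrams can simulate arbitrary quantum verification circuits. Under a gap promise, deciding whether a homology group vanishes is $\QMA$-complete. When the Gibbs state is also available, computing a small Betti number is $\BQP$-complete. Both statements hold in a single quantum degree, for knots whose Jones polynomial is easy to compute.

Several limitations remain. We control the gap only in the bidegree under consideration, which is all that the algorithm uses. As in \cite{KK}, the promise in Theorem~\ref{thm:qma} puts no gap above the kernel of a yes-instance. Theorem~\ref{thm:sim} preserves such a gap when the verifier has one, but we do not know whether every problem in $\QMA$ has such a verifier. The preparation circuit in Theorem~\ref{thm:bqp} is tailored to the instance, and we do not prove that a general-purpose Gibbs sampler mixes rapidly on these knots. We also do not address the question in \cite{S} about Betti numbers normalized by the dimension of the chain space. Finally, our gadgets have constant but very large size, so the results concern worst-case asymptotics and say nothing about tabulated or random knots.

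\end{document}
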